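\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\left\langle#1\right\rangle_R}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[The sharp Lebesgue range for time-dependent potentials]{The sharp Lebesgue range for the determination of time-dependent potentials in wave equations from full and partial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

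\begin{abstract}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded $\mathcal C^2$ domain and let $Q=(0,T)\times\Omega$. We prove that the Cauchy data of the equation $\pd_t^2u-\Delta_xu+qu=0$ on $\pd Q$ determine the potential $q$ within $L^r(0,T;L^p(\Omega))$ if and only if $p\geq\frac{n+1}2$ and $\frac1r+\frac np\leq2$. In this range, which includes the scale-invariant spaces $L^{(n+1)/2}(Q)$ and $L^1(0,T;L^n(\Omega))$, partial data suffice for every $T>0$, and they distinguish $q$ from every other integrable potential. Outside this range we construct arbitrarily small real potentials, smooth away from finitely many points, for which all integrable solutions vanish on a fixed open set. The earlier uniqueness theorems of Hu and Kian require $p>n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Throughout the paper $n\geq2$, $T>0$, and $\Omega\subset\R^n$ is a bounded domain of class $\mathcal C^2$ with outer unit normal $\nu$. We write $Q=(0,T)\times\Omega$, $\Sigma=(0,T)\times\pd\Omega$, $\Box=\pd_t^2-\Delta_x$ and $L^rL^p=L^r(0,T;L^p(\Omega))$, where $1\leq r,p\leq\infty$. Our subject is the equation
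\begin{equation}\label{wave}
\Box u+q(t,x)u=0\quad\text{in }Q.
\end{equation}
We find all the pairs $(r,p)$ for which a potential $q\in L^rL^p$ can be identified from the traces of the solutions on $\pd Q$.

\subsection{Obstruction to uniqueness and set of data}
Waves travel at finite speed. Hence lateral measurements of solutions that start from rest carry no information on $q$ near $\{0,T\}\times\Omega$, and some data at $t=0$ and $t=T$ are needed (see \cite[Subsection 1.1]{Ki1}).

For a complex valued $q\in L^1(Q)$ we take the solutions in the Hilbert space
\[X_q=\{u\in L^2(Q):\ |q|^{1/2}u\in L^2(Q)\},\qquad\norm{u}_{X_q}^2=\int_Q(1+|q|)|u|^2.\]
If $q$ is bounded, this is the usual class $L^2(Q)$. If $u\in X_q$, then $qu\in L^1(Q)$, so \eqref{wave} makes sense in $\mathcal D'(Q)$. The traces of such solutions are defined in Section 2. The set of full data is
\[C_q=\{(u_{|\Sigma},u_{|t=0},\pd_tu_{|t=0},\pd_\nu u_{|\Sigma},u_{|t=T},\pd_tu_{|t=T}):\ u\in X_q,\ \Box u+qu=0\}.\]
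Fix $\omega_0\in\mathbb S^{n-1}$ and an open subset $V'$ of $\pd\Omega$ containing $\{x\in\pd\Omega:\nu(x)\cdot\omega_0\leq0\}$. Put $V=(0,T)\times V'$ and
\[\tau u=(u_{|\Sigma},\pd_tu_{|t=0},\pd_\nu u_{|V},u_{|t=T}).\]
The set of partial data is
\[C_q(0,T,V)=\{\tau u:\ u\in X_q,\ \Box u+qu=0,\ u_{|t=0}=0\}.\]
This is the smallest of the collections of measurements studied by Hu and Kian \cite{HK}: for a given class of solutions, each of the other data sets of \cite{HK} determines it. We write $C_q^{\mathcal K}(0,T,V)$ for the subset generated by the solutions in the energy class
\[\mathcal K(Q)=\mathcal C([0,T];H^1(\Omega))\cap\mathcal C^1([0,T];L^2(\Omega)).\]

\subsection{Physical and mathematical motivations}
Unbounded potentials describe media with strong inhomogeneities that are localized in space or time. They also arise when a semilinear equation is linearized at a rough solution. For instance, the Strichartz solutions of $\Box u+u^5=0$ in three space dimensions belong to $L^8$ in space-time. The linearized equation then has the potential $5u^4\in L^2=L^{(n+1)/2}$.

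The symmetries of $\Box$ suggest where uniqueness should end. The norm of $L^rL^p$ controls the concentration of a potential under dilations when $\frac1r+\frac np\leq2$. It controls concentration along a light ray, as in Knapp's example, when $p\geq\frac{n+1}2$. This leads to the condition
\begin{equation}\label{A}
p\geq\frac{n+1}2\qquad\text{and}\qquad\frac1r+\frac np\leq2.
\end{equation}

\subsection{Known results}
Rakesh and Symes \cite{RS} recovered time-independent potentials by means of oscillating solutions. Uniqueness for time-dependent potentials goes back to Stefanov \cite{St} and to Ramm and Sj\"ostrand \cite{RSj}, and Isakov \cite{Is} showed that $C_q$ determines $q\in L^\infty(Q)$. For bounded potentials, Kian \cite{Ki1,Ki2} reduced the data to roughly one half; the result of \cite{Ki1} also restricts the support of the Dirichlet input, which we do not do here. Extensions to manifolds and to first order terms are given in \cite{KO,FK,KV}.

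The closest work is that of Hu and Kian \cite{HK}, who were the first to treat unbounded time-dependent potentials. Their Theorem 1.1 concerns $q\in L^rL^p$ with $r>2$ and $p>n$. It uses finite energy solutions and $V=\Sigma$, and it needs $T>\mathrm{Diam}(\Omega)$ when the data are restricted at both $t=0$ and $t=T$. Their Theorems 1.2 and 1.3 allow Neumann data on $V$ only, for $q\in L^p(Q)$ with $p>n+1$ and for $q\in L^\infty L^p$ with $p>n$. We are not aware of a later result for \eqref{wave} that reaches the line $\frac1r+\frac np=2$, nor of a counterexample in any space $L^rL^p$.

More is known for other equations. For $-\Delta+q$ the scale-invariant class is $L^{n/2}$. Uniqueness in this class is due to Lavine and Nachman (see \cite{DKS}), and to Chung and Tzou \cite{CT} for partial data. The recent preprint \cite{CJLT} obtains uniqueness from local data at this exponent and nonuniqueness below it. For the dynamical Schr\"odinger equation, Caro and Ruiz \cite{CR} recover scale-invariant potentials from the initial-to-final-state map (see also \cite{CCPZ}). Anttila and Tyni \cite{AT} recover an unbounded coefficient of a power nonlinearity in a wave equation, by a method that uses the nonlinearity.

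\subsection{Main results}
The first theorem gives uniqueness in the whole range \eqref{A}, endpoints included. Only one of the two potentials has to lie in this range, and $T$ is arbitrary.

\begin{Thm}\label{t1}
Let $(r,p)$ satisfy \eqref{A}, and let $q_1\in L^1(Q)$ and $q_2\in L^rL^p$. If
\begin{equation}\label{incl}
C_{q_2}(0,T,V)\subset C_{q_1}(0,T,V),
\end{equation}
then $q_1=q_2$.
\end{Thm}

The second theorem describes what happens for all the other exponents.

\begin{Thm}\label{t2}
There is an open parallelepiped $\Pi$ with $\overline\Pi\subset Q$ that has the following property. Suppose that $(r,p)$ does not satisfy \eqref{A}. Let $q_0\in\mathcal C^\infty(\R^{1+n})$ be real valued and let $\epsilon>0$. Then there is a real valued $q\in L^rL^p$ such that
\begin{enumerate}
\item[(i)] $q=q_0$ outside $\Pi$, and $\norm{q-q_0}_{L^rL^p}\leq\epsilon$;
\item[(ii)] $q$ is $\mathcal C^\infty$ outside the $2^{n+1}$ vertices of $\Pi$;
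\item[(iii)] the only $u\in L^1(\Pi)$ with $\Box u+qu=0$ in $\mathcal D'(\Pi)$ is $u=0$.
\end{enumerate}
In particular, there are distinct real potentials $q_1,q_2\in L^rL^p$, supported in $\overline\Pi$, for which \eqref{wave} has exactly the same integrable solutions.
\end{Thm}

Thus the failure of uniqueness cannot be repaired by choosing another class of integrable solutions, or by making interior measurements. Together the two theorems give the following.

\begin{cor}
For $1\leq r,p\leq\infty$ the following statements are equivalent:
\begin{enumerate}
\item[(a)] the map $q\mapsto C_q$ is injective on $L^rL^p$;
\item[(b)] the map $q\mapsto C_q(0,T,V)$ is injective on $L^rL^p$;
\item[(c)] $p\geq\frac{n+1}2$ and $\frac1r+\frac np\leq2$.
\end{enumerate}
In particular, uniqueness holds in $L^p(Q)$ if and only if $p\geq\frac{n+1}2$.
\end{cor}

The solutions used for Theorem \ref{t1} are constructed at the regularity $H^{1/2}$. In part of the range \eqref{A} it is enough to observe solutions of finite energy.

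\begin{Thm}\label{t3}
Let $q_1,q_2\in L^rL^p$ and assume one of the following:
\begin{enumerate}
\item[(a)] $r\geq1$ and $p>n$;
\item[(b)] $n\geq3$, $V=\Sigma$, $p>\frac{2n}3$ and $\frac1r+\frac np\leq2$.
\end{enumerate}
Then $C^{\mathcal K}_{q_1}(0,T,V)=C^{\mathcal K}_{q_2}(0,T,V)$ implies $q_1=q_2$.
\end{Thm}

Case (a) contains \cite[Theorem 1.1]{HK} and removes the condition $T>\mathrm{Diam}(\Omega)$. Its proof also gives Theorems 1.2 and 1.3 of \cite{HK} (see Remark \ref{rHK}). We do not determine the exact range for finite energy data. For $n=3$ and $V=\Sigma$, Theorems \ref{t2} and \ref{t3} leave open only the segment $p=2$, $r\geq2$.

We now describe the proofs. The usual argument for partial data solves an initial boundary value problem for $\Box+q_1$ and applies a Carleman estimate with boundary terms. For scale-invariant potentials this route is obstructed, because Strichartz estimates can fail in domains \cite{Iv}. We use neither of these two steps. We construct solutions for $q_2$ in the whole space, and the closed graph theorem bounds the solutions for $q_1$ that have the same data. Their difference is tested against approximate solutions of the \emph{free} equation that vanish on $\Sigma\setminus V$. These test functions undergo reflections, and we do not bound them pointwise one by one. We bound instead their mean square over the frequency and the direction. Averaging over the parameters of special solutions is an idea of Haberman and Tataru \cite{HT} for the Calder\'on problem. The weight $|q|^{1/2}$ is the one of Lavine and Nachman, and the reflections at $t=0$ and $t=T$ are taken from \cite{KO,HK}.

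For Theorem \ref{t2} we start from quasimodes, which are produced by a potential of small norm when \eqref{A} fails. Concentrated modes of this type were used in \cite{Du,DPV} to disprove Strichartz estimates. A quasimode constrains the solutions only near one point. To obtain a constraint on an open set, we place quasimodes at the vertices of a parallelepiped whose edges are light rays, and we move an arbitrary source to the vertices in $n+1$ steps. Each step cancels an error by the product of two oscillations, as in Nash's iteration. Absorbing an error into the potential is a classical device in counterexamples to unique continuation, for instance in \cite{AB,KoT}.

\subsection{Outline}
Section 2 contains the definition of the traces and the facts that we need on the free wave equation. Theorems \ref{t1}, \ref{t2} and \ref{t3} are proved in Sections 3, 4 and 5. Section 4 is independent of Sections 2 and 3.

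\section{Preliminary results}

We write $z=(t,x)$. Let $Y=W^{2,n+1}(\Omega)$, which embeds in $\mathcal C^1(\overline\Omega)\cap H^2(\Omega)$, and let $Y_0$ be the closure of $\mathcal C_0^\infty(\Omega)$ in $Y$. For $u\in L^2(Q)$ with $\Box u\in L^1(Q)$ we set
\[\mathcal B(u,v)=\int_Q(v\,\Box u-u\,\Box v),\qquad v\in\mathcal C^2([0,T];Y).\]
Since $\pd_t^2u=\Delta_xu+\Box u\in L^1(0,T;Y_0')$, we have $u\in W^{2,1}(0,T;Y_0')$. This defines $u$ and $\pd_tu$ at $t=0$ and $t=T$ as elements of $Y_0'\subset\mathcal D'(\Omega)$.

The map $\varphi\mapsto(\varphi_{|\pd\Omega},\pd_\nu\varphi)$ sends $Y$ onto $W^{2-\frac1{n+1},n+1}(\pd\Omega)\times W^{1-\frac1{n+1},n+1}(\pd\Omega)$ and has kernel $Y_0$ (see \cite[Section 1.5.1]{Gr}). For $\theta\in\mathcal C_0^\infty(0,T)$, the functional $\varphi\mapsto\mathcal B(u,\theta\varphi)$ vanishes on $Y_0$. Hence the identity
\[\mathcal B(u,\theta\varphi)=\langle u_{|\Sigma},\theta\,\pd_\nu\varphi\rangle-\langle\pd_\nu u_{|\Sigma},\theta\,\varphi_{|\pd\Omega}\rangle,\qquad\varphi\in Y,\]
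defines the two lateral traces. The restriction $\pd_\nu u_{|V}$ is obtained by taking $\varphi_{|\pd\Omega}$ supported in $V'$. All these traces are the classical ones when $u$ is smooth. Each of their values on a test function is continuous for the norm $\norm u_{L^2(Q)}+\norm{\Box u}_{L^1(Q)}$.

We call $v\in\mathcal C^2([0,T];Y)$ \emph{admissible} if $v(T,\cdot)=0$, if $v(0,\cdot)=0$ on $\pd\Omega$, and if $v_{|\Sigma}$ is supported in $[0,T]\times K$ for some compact set $K\subset V'$.

\begin{lem}\label{green}
Let $w\in L^2(Q)$ satisfy $\Box w\in L^1(Q)$, $w_{|t=0}=0$ and $\tau w=0$. Then $\mathcal B(w,v)=0$ for every admissible $v$.
\end{lem}

\begin{proof}
Suppose first that $v$ vanishes for $t$ near $0$ and $T$. Then $v$ is a limit in $\mathcal C^2([0,T];Y)$ of finite sums of products $\theta\varphi$, with $\theta\in\mathcal C_0^\infty(0,T)$ and $\varphi_{|\pd\Omega}$ supported in $K$. The claim follows from $w_{|\Sigma}=0$ and $\pd_\nu w_{|V}=0$. Suppose next that $v$ vanishes for $x$ near $\pd\Omega$. Then $v\in\mathcal C^2([0,T];Y_0)$, and an integration by parts in $t$ gives
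\[\mathcal B(w,v)=\big[\langle\pd_tw,v\rangle-\langle w,\pd_tv\rangle\big]_{t=0}^{t=T}=0.\]

In general, take cutoffs $\theta_\epsilon(t)$ and $\eta_\epsilon(x)$ that equal $1$ near $\{0,T\}$ and near $\pd\Omega$ respectively, are supported within distance $\epsilon$ of these sets, and have derivatives of order $k$ of size $O(\epsilon^{-k})$. By the two cases above, $\mathcal B(w,v)=\mathcal B(w,v_\epsilon)$ with $v_\epsilon=\theta_\epsilon\eta_\epsilon v$. The function $v$ is Lipschitz and vanishes on $\{0,T\}\times\pd\Omega$. So $v=O(\epsilon)$ on the support of $\theta_\epsilon\eta_\epsilon$, a set of measure $O(\epsilon^2)$. It follows that $\Box v_\epsilon$ is bounded in $L^2(Q)$ and supported in this set, and therefore $\mathcal B(w,v_\epsilon)\to0$.
\end{proof}

We turn to the free Cauchy problem. Let $EF$ be the solution of $\Box w=F$ in $(0,T)\times\R^n$ with zero Cauchy data at $t=0$. Call $(a,b)$ a Strichartz pair if $2<a\leq\infty$, $2\leq b<\infty$ and $\frac1a+\frac{n-1}{2b}\leq\frac{n-1}4$. By \cite[Corollary 1.3]{KT}, if $(a,b)$ and $(\tilde a,\tilde b)$ are Strichartz pairs and $\frac1a+\frac nb=\frac n2-\gamma=\frac1{\tilde a'}+\frac n{\tilde b'}-2$, then
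\begin{equation}\label{str}
\norm{EF}_{L^a(0,T;L^b(\R^n))}+\norm{EF}_{\mathcal C([0,T];\dot H^\gamma)}+\norm{\pd_tEF}_{\mathcal C([0,T];\dot H^{\gamma-1})}\leq C\norm F_{L^{\tilde a'}(0,T;L^{\tilde b'}(\R^n))}.
\end{equation}
We apply $E$ to functions on $Q$ by extending them by zero, and we restrict the result to $Q$.

Finally we need the backward Dirichlet problem. Let $A$ be the square root of the Dirichlet realization of $-\Delta_x$ in $L^2(\Omega)$. For $G\in\mathcal C_0^\infty(Q)$ put
\[SG(t)=\int_t^TA^{-1}\sin\big((t'-t)A\big)G(t')\,dt'.\]
Let $d_\Omega(x,x')$ be the infimum of the lengths of the paths that join $x$ to $x'$ in $\Omega$.

\begin{lem}\label{lS}
For all $\varrho>0$ and $f\in D(A^n)$,
\begin{equation}\label{bern}
\norm f_{L^\infty(\Omega)}\leq C\varrho^{n/2}\big(\norm f_{L^2(\Omega)}+\varrho^{-n}\norm{A^nf}_{L^2(\Omega)}\big).
\end{equation}
The operator $S$ is continuous from $\mathcal C_0^\infty(Q)$ to $\mathcal C^2([0,T];Y)\cap\mathcal C^\infty(Q)$. The function $SG$ is admissible, it solves $\Box SG=G$, and
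\begin{equation}\label{en}
\sup_t\norm{A^kSG(t)}_{L^2(\Omega)}\leq C_k\sup_t\norm{G(t)}_{H^{k-1}(\Omega)},\qquad k=0,1,2,\dots
\end{equation}
The Schwartz kernel $K_S\in\mathcal D'(Q\times Q)$ of $S$ satisfies
\begin{equation}\label{speed}
\supp K_S\subset\{(z,z'):\ t'-t\geq d_\Omega(x,x')\}.
\end{equation}
\end{lem}

\begin{proof}
The Dirichlet heat kernel is dominated by the Gaussian kernel, so $\norm{e^{-sA^2}}_{L^2\to L^\infty}\leq Cs^{-n/4}$. The formula
\[(1+\varrho^{-2}A^2)^{-n/2}=\Gamma(n/2)^{-1}\int_0^\infty e^{-s}s^{\frac n2-1}e^{-s\varrho^{-2}A^2}\,ds\]
then shows that this operator maps $L^2$ to $L^\infty$ with norm at most $C\varrho^{n/2}$. This gives \eqref{bern}.

By the spectral theorem, $h=SG$ belongs to $\mathcal C^\infty([0,T];D(A^k))$ for all $k$, solves $\Box h=G$ and satisfies \eqref{en}. It vanishes on $[0,T]\times\pd\Omega$ and for $t$ near $T$. By \eqref{bern} and the $W^{2,n+1}$ regularity for the Dirichlet problem \cite[Theorem 9.15 and Lemma 9.17]{GT}, the space $D(A^{n+2})$ embeds in $Y$. Smoothness in $Q$ follows from interior elliptic regularity.

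To prove \eqref{speed}, let $z_0,z_0'\in Q$ satisfy $t_0'<c<t_0+d_\Omega(x_0,x_0')$. Put $d=d_\Omega(\cdot,x_0')$, so that $|\nabla d|\leq1$, and let $G$ be supported in $\{t+d(x)<c\}$. Take a smooth, bounded, nondecreasing function $\chi$ that vanishes exactly on $(-\infty,c]$, and set
\[e(t)=\int_\Omega\chi(t+d)\big(|\pd_th|^2+|\nabla_xh|^2\big)dx.\]
Then
\[e'(t)=\int_\Omega\chi'(t+d)\big(|\pd_th|^2+|\nabla_xh|^2-2\re(\overline{\pd_th}\,\nabla d\cdot\nabla_xh)\big)dx\geq0\]
and $e(T)=0$. Hence $e=0$, and $h=0$ on $\{t+d(x)>c\}$. So $K_S$ vanishes near $(z_0,z_0')$.
\end{proof}

\section{Proof of Theorem \ref{t1}}

For $\xi=\lambda\omega$ with $\lambda\geq1$ and $\omega\in\mathbb S^{n-1}$ we write
\[\phi=t+x\cdot\omega,\qquad L=\pd_t-\omega\cdot\nabla_x,\qquad e_\xi=e^{i\lambda(t+x\cdot\omega)}-e^{i\lambda(-t+x\cdot\omega)}=e^{i\lambda\phi}(1-e^{-2i\lambda t}).\]
Note that $\Box e_\xi=0$ and $e_\xi(0,\cdot)=0$. Theorems \ref{t1} and \ref{t3} will both be deduced from the following criterion.

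\begin{prop}\label{key}
Let $q_1,q_2\in L^1(Q)$. Suppose that for $j=1,2$ there is a bounded continuous map $\xi\mapsto u_{j,\xi}$ from $\{|\xi|\geq1\}$ to $X_{q_j}$ such that
\[(\Box+q_j)u_{j,\xi}=0,\qquad{u_{j,\xi}}_{|t=0}=0,\qquad\tau u_{1,\xi}=\tau u_{2,\xi}.\]
Suppose also that $\{u_{2,\xi}-e_\xi:|\xi|\geq1\}$ is relatively compact in $L^2(Q)$. Then $q_1=q_2$.
\end{prop}

In Subsection 3.1 we construct such solutions under the hypotheses of Theorem \ref{t1}. The remaining subsections prove the proposition.

\subsection{Oscillating solutions}
Assume \eqref{A}. Since $Q$ is bounded, we may replace $p$ by $\min(p,n)$ and then decrease $r$. So we may assume that
\begin{equation}\label{crit}
\frac{n+1}2\leq p\leq n,\qquad\frac1r+\frac np=2.
\end{equation}
In particular $r<\infty$. Put $a=2r'$ and $b=2p'$. Then $a>2$, $b<\infty$ and $\frac1a+\frac nb=\frac{n-1}2$. The inequality $\frac1a+\frac{n-1}{2b}\leq\frac{n-1}4$ is equivalent to $p\geq\frac{n+1}2$. Hence \eqref{str} holds with $(\tilde a,\tilde b)=(a,b)$ and $\gamma=\frac12$. H\"older's inequality gives
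\begin{equation}\label{hold}
\norm{qu}_{L^{a'}L^{b'}}\leq\norm q_{L^rL^p}\norm u_{L^aL^b},\qquad\int_Q|q||u|^2\leq\norm q_{L^rL^p}\norm u_{L^aL^b}^2.
\end{equation}

\begin{lem}\label{go}
Let $q\in L^rL^p$, with $(r,p)$ as in \eqref{crit}. Then $u\mapsto u+E(qu)$ is invertible on $L^aL^b$. The solution $u_\xi$ of $u+E(qu)=e_\xi$ solves \eqref{wave} and vanishes at $t=0$. The map $\xi\mapsto u_\xi\in X_q$ is bounded and continuous, and $\{u_\xi-e_\xi\}$ is relatively compact in $L^2(Q)$.
\end{lem}

\begin{proof}
The invertibility follows from a standard splitting argument. Divide $(0,T)$ into finitely many intervals on which the norm of $q$ is at most $1/(2C)$, with $C$ as in \eqref{str}. With respect to this division, the bounded operator $u\mapsto E(qu)$ is block triangular, and its diagonal blocks have norm at most $\frac12$.

The map $\xi\mapsto e_\xi\in L^\infty(Q)$ is bounded and continuous, and $L^aL^b$ embeds in $X_q$ by \eqref{hold}. This proves all the claims except the last one. By \eqref{str}, the functions $E(qu_\xi)$ are bounded in $\mathcal C([0,T];\dot H^{1/2})\cap\mathcal C^1([0,T];\dot H^{-1/2})$. Since $\norm f_{L^2}^2\leq\norm f_{\dot H^{1/2}}\norm f_{\dot H^{-1/2}}$, they are bounded in $\mathcal C([0,T];H^{1/2}(\Omega))\cap\mathcal C^{1/2}([0,T];L^2(\Omega))$. The theorems of Rellich and Ascoli now give the compactness.
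\end{proof}

Let $u_{2,\xi}$ be the solutions given by Lemma \ref{go} for $q=q_2$. To obtain $u_{1,\xi}$ we use the argument of Douglas' range inclusion lemma \cite{Do}. The spaces
\[N_j=\{u\in X_{q_j}:\ \Box u+q_ju=0,\ u_{|t=0}=0\},\qquad j=1,2,\]
are closed in $X_{q_j}$. The map $\tau$ is continuous from each $N_j$ to one and the same Hausdorff space, namely the space of traces with its weak topology. By \eqref{incl}, for each $u\in N_2$ there is exactly one $Pu\in N_1$ that is orthogonal to $N_1\cap\ker\tau$ and satisfies $\tau Pu=\tau u$. The map $P$ is linear and its graph is closed, so it is bounded. Therefore $u_{1,\xi}=Pu_{2,\xi}$ and $u_{2,\xi}$ satisfy the hypotheses of Proposition \ref{key}.

\subsection{Test functions attached to a chord}
The function $\nu\cdot\omega_0$ is positive on the compact set $\pd\Omega\setminus V'$. Hence $\omega_0$ has an open neighborhood $W_0$ in $\mathbb S^{n-1}$ such that $\{\nu\cdot\omega\leq0\}\subset V'$ for all $\omega\in W_0$. Fix $\omega_1\in W_0$. Call $y_1\in\R^n$ \emph{regular} if the line $t\mapsto y_1-t\omega_1$ is nowhere tangent to $\pd\Omega$ and does not meet $\pd\Omega$ at the times $0$, $T$ and $2T$. By Sard's theorem, applied to the projection of $\pd\Omega$ onto $\omega_1^\perp$, almost every point is regular.

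Let $y_1$ be regular. The set $\{t\in\R:y_1-t\omega_1\in\Omega\}$ is a finite union of open intervals with disjoint closures. Let $(t_-,t_+)$ be one of them that meets $(0,T)$. At the exit point $y_1-t_+\omega_1$ we have $\nu\cdot\omega_1<0$, so this point lies in $V'$. Choose $t_0,t_1$ with
\[\max(t_-,0)<t_0<t_1<\min(t_+,T),\]
and put $J=(t_--\epsilon,t_++\epsilon)$ with $\epsilon>0$ small. Let $B$ be a closed ball centered at $y_1$ and $W$ a closed spherical cap centered at $\omega_1$. By transversality, if $B$ and $W$ are small enough, then for all $(y,\omega)\in B\times W$:
\begin{enumerate}
\item[(G1)] the set $\{t\in J:y-t\omega\in\Omega\}$ is an open interval containing $[t_0,t_1]$;
\item[(G2)] $y-t\omega\notin\overline\Omega$ for $t=t_--\epsilon$ and for $t\in[t_++\frac\epsilon2,t_++\epsilon]$;
\item[(G3)] $y-t\omega\notin\pd\Omega\setminus V'$ for $t\in[t_0,t_++\epsilon]$.
\end{enumerate}

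Let $\alpha$ be a smooth function supported in the interior of $B$. Let $\kappa\in\mathcal C_0^\infty(t_0,t_++\epsilon)$ equal $1$ on $[t_1,t_++\frac\epsilon2]$. For $\omega\in W$ put
\[a_\omega(t,x)=\kappa(t)\alpha(x+t\omega),\qquad g_\omega=(La_\omega)_{|\R\times\Omega}=\big(\kappa'(t)\alpha(x+t\omega)\big)_{|\R\times\Omega}.\]
By (G1) and (G2), the functions $g_\omega$ are supported in a fixed compact subset of $[t_0,t_1]\times\Omega$. For $\xi=\lambda\omega$ we define
\begin{equation}\label{v}
\begin{gathered}
b_\xi=a_\omega e^{-i\lambda\phi},\qquad G_\xi=2i\lambda g_\omega e^{-i\lambda\phi},\qquad h_\xi=SG_\xi,\\
v_\xi(t,x)=b_\xi(t,x)-b_\xi(2T-t,x)+h_\xi(t,x).
\end{gathered}
\end{equation}
In $\R\times\Omega$ we have $\Box b_\xi=e^{-i\lambda\phi}\Box a_\omega-G_\xi$, and $G_\xi=0$ for $t\geq T$. Therefore
\begin{equation}\label{boxv}
\Box v_\xi(t,x)=(e^{-i\lambda\phi}\Box a_\omega)(t,x)-(e^{-i\lambda\phi}\Box a_\omega)(2T-t,x)\quad\text{in }Q.
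\end{equation}

The function $v_\xi$ is admissible. Indeed, it vanishes at $t=T$, and the condition on $\Sigma$ follows from (G3). Moreover $a_\omega(0,\cdot)=0$. Finally, since $y_1-2T\omega_1\notin\pd\Omega$, we have $a_\omega(2T,\cdot)=0$ on $\pd\Omega$ once $B$ and $W$ are small enough, which we assume.

\subsection{Averaged estimates}
Fix $\beta\in\mathcal C_0^\infty(1,2)$ with $\beta\geq0$ and $\int\beta=1$. For $R\geq1$ we define a probability measure $\mu_R$ by
\[\av{F_\xi}=\int F_\xi\,d\mu_R(\xi)=\frac1{|W|}\int_W\int_\R F_{\lambda\omega}\,\beta(\lambda/R)\,\frac{d\lambda}R\,d\omega.\]
It is supported in $\{R\leq|\xi|\leq2R\}$, and its density with respect to $d\xi$ is at most $CR^{-n}$. The constants below are independent of $R$ and $\xi$.

\begin{lem}\label{sq}
Let $f_\xi$ denote either $v_\xi$ or $\Box v_\xi$. Then $\norm{f_\xi}_{L^2(Q)}+\norm{h_\xi}_{L^2(Q)}\leq C$. Moreover, for all $\psi\in L^2(Q)$ and $\varphi\in\mathcal C_0^\infty(Q)$,
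\begin{align}
\sup_{z\in Q}\av{|f_\xi(z)|^2}&\leq C,\label{sq1}\\
\av{\Big|\int_Q\psi f_\xi\Big|^2}&\leq CR^{-n}\norm\psi_{L^2(Q)}^2,\label{sq2}\\
\sup_{z\in Q}\av{|S(\varphi f_\xi)(z)|^2}&\leq C_\varphi R^{-1}.\label{sq3}
\end{align}
\end{lem}

\begin{proof}
We have
\begin{equation}\label{div}
G_\xi=-2\,\mathrm{div}_x\big(\omega g_\omega e^{-i\lambda\phi}\big)+2(\omega\cdot\nabla_xg_\omega)e^{-i\lambda\phi}.
\end{equation}
So $G_\xi(t)$ is bounded in $H^{-1}(\Omega)$, and the first claim follows from \eqref{en}, \eqref{v} and \eqref{boxv}.

We prove the other claims by duality. Let $c$ lie in the unit ball of $L^2(\mu_R)$, and for any family $F_\xi$ write $F_c=\av{c(\xi)F_\xi}$. It suffices to show that, uniformly in $c$,
\begin{equation}\label{dual}
\norm{f_c}_{L^\infty(Q)}\leq C,\qquad\norm{f_c}_{L^2(Q)}\leq CR^{-n/2},\qquad\norm{S(\varphi f_c)}_{L^\infty(Q)}\leq C_\varphi R^{-1/2}.
\end{equation}

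Consider first a family of the form $F_\xi=k_\xi(t,x)e^{-ix\cdot\xi}$, where $k_\xi(t,\cdot)$ stays in a bounded subset of $\mathcal C_0^\infty(\R^n)$. Write $k_\xi(t,x)=\int\hat k_\xi(t,\eta)e^{ix\cdot\eta}d\eta$. The function $\sup_{t,\xi}|\hat k_\xi(t,\eta)|$ is integrable in $\eta$. For each $\eta$, Plancherel's theorem and the bound on the density of $\mu_R$ give
\[\Big\|\int c(\xi)\hat k_\xi(t,\eta)e^{-ix\cdot\xi}d\mu_R(\xi)\Big\|_{L^2(\R^n)}\leq CR^{-n/2}\sup_\xi|\hat k_\xi(t,\eta)|.\]
We integrate in $\eta$ and treat the $x$-derivatives in the same way. The result is
\begin{equation}\label{pl}
\sup_t\norm{F_c(t)}_{H^k(\R^n)}\leq C_kR^{k-n/2},\qquad k=0,1,2,\dots
\end{equation}

This applies to the bounded families $v_\xi-h_\xi$ and $\Box v_\xi$. Together with \eqref{div} it also gives $\norm{G_c(t)}_{H^{k-1}(\Omega)}\leq C_kR^{k-n/2}$ for $k\geq0$. By \eqref{en},
\begin{equation}\label{hc}
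\sup_t\norm{A^kh_c(t)}_{L^2(\Omega)}\leq C_kR^{k-n/2},\qquad k=0,1,2,\dots
\end{equation}
Now \eqref{bern} with $\varrho=R$ yields $\norm{h_c}_{L^\infty(Q)}\leq C$. This proves the first two inequalities in \eqref{dual}.

By \eqref{pl}, \eqref{hc} and interior elliptic regularity, $\norm{(\varphi f_c)(t)}_{H^k(\Omega)}\leq C_{\varphi,k}R^{k-n/2}$ for $k\geq0$. Hence \eqref{en} gives
\[\norm{S(\varphi f_c)(t)}_{L^2(\Omega)}\leq C_\varphi R^{-n/2},\qquad\norm{A^nS(\varphi f_c)(t)}_{L^2(\Omega)}\leq C_\varphi R^{n-1-n/2}.\]
The third inequality in \eqref{dual} follows from \eqref{bern} with $\varrho=R^{1-1/n}$.
\end{proof}

The next lemma shows that, on average, only the chosen chord contributes to the product $e_\xi v_\xi$.

\begin{lem}\label{lim}
For every $q\in L^1(Q)$,
\[\lim_{R\to\infty}\av{\int_Qq\,e_\xi v_\xi}=\frac1{|W|}\int_W\int_Qq(t,x)\mathbf 1_J(t)\,\alpha(x+t\omega)\,dx\,dt\,d\omega.\]
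\end{lem}

\begin{proof}
By \eqref{sq1}, the functions $\av{e_\xi v_\xi}$ are bounded in $L^\infty(Q)$, so we may assume that $q\in\mathcal C_0^\infty(Q)$. Write $[F_\lambda]_R=\int F_\lambda\,\beta(\lambda/R)\,d\lambda/R$. The products $e_\xi v_\xi$ are bounded in $L^2(Q)$. By dominated convergence it is therefore enough to show, for each fixed $\omega\in W$, that
\begin{equation}\label{weak}
[e_{\lambda\omega}v_{\lambda\omega}]_R\to\mathbf 1_J(t)\,\alpha(x+t\omega)\quad\text{in }\mathcal D'(Q).
\end{equation}
Put $H_\lambda=e^{i\lambda\phi}h_{\lambda\omega}$, which is bounded in $L^2(Q)$. Then
\[e_{\lambda\omega}v_{\lambda\omega}=(1-e^{-2i\lambda t})\big(a_\omega+H_\lambda-a_\omega(2T-t,x)e^{-2i\lambda(T-t)}\big).\]
The averages of $e^{-2i\lambda t}$, $e^{-2i\lambda(T-t)}$ and $e^{-2i\lambda T}$ are bounded and tend to zero at each point of $Q$. It remains to study $[H_\lambda]_R$ and $[e^{-2i\lambda t}H_\lambda]_R$.

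Let $\sigma\in\{0,2\}$ and $\Psi_\sigma(z,z')=\phi(z')-\phi(z)+\sigma t$. Let $\tilde\beta$ be the Schwartz function $\tilde\beta(s)=2i\int\lambda\beta(\lambda)e^{-i\lambda s}d\lambda$. For $\varphi\in\mathcal C_0^\infty(Q)$,
\begin{equation}\label{ker}
\int_Q\varphi\,[e^{-i\sigma\lambda t}H_\lambda]_R=\big\langle K_S,\ \varphi(z)g_\omega(z')\,R\,\tilde\beta\big(R\Psi_\sigma(z,z')\big)\big\rangle.
\end{equation}
Suppose that $\Psi_\sigma$ has no zero on the compact set $\supp K_S\cap(\supp\varphi\times\supp g_\omega)$. Then the test function in \eqref{ker} tends to zero, with all its derivatives, in a neighborhood of $\supp K_S$. So \eqref{ker} tends to zero.

By \eqref{speed}, on $\supp K_S$ we have
\begin{equation}\label{caus}
\phi(z')-\phi(z)=t'-t+(x'-x)\cdot\omega\geq d_\Omega(x,x')-|x-x'|\geq0.
\end{equation}
Hence $\Psi_2>0$ on $\supp K_S$, and $[e^{-2i\lambda t}H_\lambda]_R\to0$ in $\mathcal D'(Q)$.

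If $\Psi_0$ vanishes at a point of $\supp K_S$, then equality holds throughout \eqref{caus}. This forces $t'\geq t$, $x'=x-(t'-t)\omega$ and $d_\Omega(x,x')=|x-x'|$. The last equality implies that the segment $[x,x']$ lies in $\overline\Omega$. If in addition $z'\in\supp g_\omega$, then (G2) shows that $z$ belongs to the relatively closed set
\[Z=\{(t,x)\in Q:\ t_--\epsilon\leq t\leq t_1,\ x+t\omega\in\supp\alpha\}.\]
Therefore every weak limit point $H$ of $[H_\lambda]_R$ in $L^2(Q)$, as $R\to\infty$, vanishes outside $Z$.

The equation $\Box h_\xi=G_\xi$ can be written as $L(H_\lambda+a_\omega)=(2i\lambda)^{-1}\Box H_\lambda$. Hence $L(H+a_\omega)=0$ in $Q$. We pass to the coordinates $(t,y)$ with $y=x+t\omega$, in which $L=\pd_t$. The function $H+a_\omega$ vanishes almost everywhere outside the open subset of $Q$ where $t\in J$ and $y$ is interior to $B$. By (G1), the sections $\{y=\text{const}\}$ of this subset are intervals containing $[t_0,t_1]$, so there $H+a_\omega$ depends on $y$ only. On the part of a section where $t>t_1$ we have $H=0$, and $a_\omega=\alpha(y)$ by (G2). Thus $H+a_\omega=\mathbf 1_J(t)\alpha(y)$ for every limit point $H$. This proves \eqref{weak}.
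\end{proof}

\subsection{Completion of the proof of Theorem \ref{t1}}
It remains to prove Proposition \ref{key}. Put $m_j=1+|q_j|$ and $w_\xi=u_{1,\xi}-u_{2,\xi}$. By Lemma \ref{green},
\begin{equation}\label{id}
\int_Q(q_2u_{2,\xi}-q_1u_{1,\xi})\,v=\int_Qw_\xi\,\Box v\qquad\text{for every admissible }v.
\end{equation}
We will use the following form of the Cauchy--Schwarz inequality, valid for any weight $m>0$:
\begin{equation}\label{cs}
\av{\int_Q|\psi F_\xi f_\xi|}\leq\norm{m^{-1/2}\psi}_{L^2(Q)}\ \sup_\xi\norm{m^{1/2}F_\xi}_{L^2(Q)}\ \sup_{z\in Q}\av{|f_\xi(z)|^2}^{1/2}.
\end{equation}
All limits below are taken as $R\to\infty$.

\emph{Step 1.} Let $\varphi\in\mathcal C_0^\infty(Q)$, and let $f_\xi$ be $v_\xi$ or $\Box v_\xi$. We apply \eqref{id} to $v=S(\varphi f_\xi)$. We estimate the left hand side by \eqref{cs}, with $\psi=q_j$ and $m=m_j$, and by \eqref{sq3}. This gives
\begin{equation}\label{s1}
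\av{\int_Q\varphi\,w_\xi f_\xi}=O(R^{-1/2}).
\end{equation}
Take $f_\xi=\Box v_\xi$ and let $\varphi$ tend to $1$ in $L^2(Q)$. By \eqref{cs} with $m=1$ and \eqref{sq1}, we get $\av{\int_Qw_\xi\Box v_\xi}\to0$. So \eqref{id} with $v=v_\xi$ yields
\begin{equation}\label{s2}
\av{\int_Q(q_2u_{2,\xi}-q_1u_{1,\xi})v_\xi}\to0.
\end{equation}

\emph{Step 2.} We claim that
\begin{equation}\label{s3}
\av{\int_Q\varphi\,(u_{j,\xi}-e_\xi)v_\xi}\to0,\qquad j=1,2,\quad\varphi\in\mathcal C_0^\infty(Q).
\end{equation}
Given $\delta>0$, cover the relatively compact set $\{\varphi(u_{2,\xi}-e_\xi)\}$ by finitely many balls of $L^2(Q)$ of radius $\delta$, with centers $\psi_k$. For $j=2$, the modulus of the average in \eqref{s3} is at most $C\delta+\sum_k\av{|\int_Q\psi_kv_\xi|}$, and the sum tends to zero by \eqref{sq2}. The case $j=1$ then follows from \eqref{s1}.

The functions $u_{j,\xi}-e_\xi$ are bounded in $X_{q_j}$. Also, $q_j$ is a limit of functions $\varphi\in\mathcal C_0^\infty(Q)$ in $L^2(Q;m_j^{-1}dz)$. By \eqref{cs} and \eqref{sq1}, the limit \eqref{s3} therefore remains true with $q_j$ in place of $\varphi$. Put $q=q_2-q_1$, extended by zero to $\R^{1+n}$. Then \eqref{s2} becomes $\av{\int_Qq\,e_\xi v_\xi}\to0$.

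\emph{Step 3.} We apply Lemma \ref{lim} and then let the cap $W$ shrink to $\omega_1$. This gives
\[\int_Qq(t,x)\mathbf 1_J(t)\,\alpha(x+t\omega_1)\,dx\,dt=0.\]
We add these identities over the finitely many intervals $(t_-,t_+)$ that meet $(0,T)$. If $\epsilon$ and then $B$ are small, the corresponding intervals $J$ are disjoint, and they cover $\{t\in(0,T):y-t\omega_1\in\Omega\}$ for all $y\in B$. Here we use that the line through $y_1$ does not meet $\pd\Omega$ at the times $0$ and $T$. As $\alpha$ is arbitrary, the integrable function $y\mapsto\int_\R q(t,y-t\omega_1)\,dt$ vanishes almost everywhere near each regular point. Hence it vanishes almost everywhere in $\R^n$.

Taking the Fourier transform in $y$, we find that $\hat q(\omega\cdot\eta,\eta)=0$ for all $\omega\in W_0$ and $\eta\in\R^n$. The map $(\omega,\eta)\mapsto(\omega\cdot\eta,\eta)$ is a submersion at $(\omega_0,\eta_0)$ whenever $\eta_0\neq0$ is orthogonal to $\omega_0$. So the real-analytic function $\hat q$ vanishes on an open subset of $\R^{1+n}$, and $q=0$. This proves Proposition \ref{key}, and with it Theorem \ref{t1}.\qed

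\begin{rem}
The proof uses only that $1\leq m_j\leq1+|q_j|$ and $|q_j|^2/m_j\in L^1(Q)$. If $q_1,q_2\in L^2(Q)$ we may take $m_j=1$, and then Theorem \ref{t1} also holds with $X_{q_j}$ replaced by $L^2(Q)$. For $n\geq3$ this covers all $q_1,q_2\in L^{(n+1)/2}(Q)$.
\end{rem}

\section{Proof of Theorem \ref{t2}}

In this section $(r,p)$ does not satisfy \eqref{A}. Let $\theta_1,\dots,\theta_n$ be the canonical basis of $\R^n$ and let $\theta_0=-\theta_1$. The lightlike vectors $(1,\theta_j)$, $0\leq j\leq n$, form a basis of $\R^{1+n}$. We fix $z_*\in Q$ and introduce coordinates $s=(s_0,\dots,s_n)$ by $z=z_*+\sum_js_j(1,\theta_j)$. With $\psi_j=t-\theta_j\cdot x$ we have, for smooth $a$ and $\Lambda\in\R$,
\begin{equation}\label{tr}
\Box(ae^{i\Lambda\psi_j})=e^{i\Lambda\psi_j}(\Box a+2i\Lambda\pd_{s_j}a).
\end{equation}
Let $\Pi_d=\{\max_j|s_j|<d\}$, and let $\mathcal V_d$ be the set of its vertices. We take $\Pi=\Pi_D$, with $D$ so small that $\overline\Pi\subset Q$.

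The main step is to show that a small change of the potential brings a given function close to the image of $\mathcal C_0^\infty(\Pi)$ under $\Box+q$.

\begin{prop}\label{step}
Let $0<d<d'<D$, $N\in\mathbb N$ and $\epsilon>0$, and let $U$ be a neighborhood of $\mathcal V_d$. Let $q\in\mathcal C^\infty(\R^{1+n})$ and $f\in\mathcal C_0^\infty(\Pi_d)$ be real valued. Then there are real valued functions $\tilde q$ and $v$, with $\tilde q-q$ and $v$ in $\mathcal C_0^\infty(\Pi_{d'})$, such that
\[\norm{\tilde q-q}_{L^rL^p}\leq\epsilon,\qquad\norm{\tilde q-q}_{\mathcal C^N(\R^{1+n}\setminus U)}\leq\epsilon,\qquad\norm{(\Box+\tilde q)v-f}_{L^\infty}\leq\epsilon.\]
\end{prop}

The construction depends on a small parameter $\rho>0$. We call a family $F=F_\rho$ of smooth functions \emph{moderate} if for every $k$ there is $M_k$ such that $\norm F_{\mathcal C^k(\overline\Pi)}=O(\rho^{-M_k})$ as $\rho\to0$. Moderate families are stable under sums, products, differentiation and the operators
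\[I_jF(s)=\int_0^{s_j}F(s_0,\dots,s_{j-1},\sigma,s_{j+1},\dots,s_n)\,d\sigma.\]
Unless another norm is named, the symbol $O(\cdot)$ refers to the norm of $L^\infty(\Pi)$.

\subsection{Quasimodes at the vertices}
The failure of \eqref{A} is used only in this subsection. It allows us to fix an integer $m\geq0$ such that
\[\gamma:=\frac1r+\frac np-2+m\Big(\frac{n+1}p-2\Big)>0.\]
Indeed, we take $m=0$ if $\frac1r+\frac np>2$, and we take $m$ large if $p<\frac{n+1}2$. Put $\delta=\rho^{2+2m}$.

\begin{lem}\label{quasi}
There are real moderate families $q^{(0)}$ and $\Phi$ with the following properties as $\rho\to0$.
\begin{enumerate}
\item[(i)] The functions $q^{(0)}-q$ and $\Phi$ are supported within distance $O(\rho|\log\rho|)$ of $\mathcal V_d$.
\item[(ii)] $\norm{q^{(0)}-q}_{L^rL^p}\to0$.
\item[(iii)] $(\Box+q^{(0)})\Phi=O(\rho^k)$ for every $k$.
\item[(iv)] For any fixed $C$ and small $\rho$, we have $\Phi\geq\frac12$ within distance $C\delta$ of $\mathcal V_d$.
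\end{enumerate}
\end{lem}

\begin{proof}
The contributions of different vertices will have disjoint supports. So we consider a single vertex, which we translate to the origin. Write $x=(x_1,x')$ and
\[\zeta=(\zeta_0,\zeta_1,\zeta')=\Big(\frac{t+x_1}\rho,\ \frac{t-x_1}{\rho^{1+2m}},\ \frac{x'}{\rho^{1+m}}\Big).\]
Then $\Box=\delta^{-1}(4\pd_{\zeta_0}\pd_{\zeta_1}-\Delta_{\zeta'})$. Hence $\Box e^{-|\zeta|^2}=\delta^{-1}P(\zeta)e^{-|\zeta|^2}$ for a fixed real quadratic polynomial $P$. Let $\ell=|\log\rho|$, and let $\chi\in\mathcal C_0^\infty(\{|\zeta|<2\})$ be real and equal to $1$ for $|\zeta|\leq1$. We set
\[\Phi=\chi(\zeta/\ell)\,e^{-|\zeta|^2},\qquad q^{(0)}=q-\chi\big(\zeta/(2\ell)\big)\big(q+\delta^{-1}P(\zeta)\big).\]
These families are moderate and satisfy (i). Property (iv) holds because $\zeta=O(\rho)$ when $|z|\leq C\delta$. On $\supp\Phi$ we have $q^{(0)}=-\delta^{-1}P$, so
\[(\Box+q^{(0)})\Phi=[\Box,\chi(\zeta/\ell)]e^{-|\zeta|^2}=O(\delta^{-1}e^{-\ell^2}).\]
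This gives (iii). Finally, $q^{(0)}-q=O(\ell^2\rho^{-2-2m})$. Its support lies in a time interval of length $O(\ell\rho)$, and each time slice of the support has measure $O(\ell^n\rho^{n+(n+1)m})$. Hence $\norm{q^{(0)}-q}_{L^rL^p}\leq C\ell^{n+3}\rho^\gamma$, which gives (ii).
\end{proof}

\subsection{Transport of a source to the vertices}
Choose $0<c_0<\dots<c_{n+1}<d$, independent of $\rho$, with $\supp f\subset\Pi_{c_0}$. For $0\leq j\leq n+1$ let
\[F_j=\big\{s:\ \big||s_i|-d\big|\leq j\delta\ \text{ for }i<j,\quad|s_i|\leq c_j\ \text{ for }i\geq j\big\}.\]
Thus $F_j$ lies close to faces of $\Pi_d$ of codimension $j$, and $F_{n+1}$ is a union of small cubes around the vertices.

\begin{lem}\label{lam}
For $0\leq j\leq n+1$ and small $\rho$ there are real moderate families $q^{(j)}$, $v^{(j)}$, $g^{(j)}$, with $q^{(0)}$ as in Lemma \ref{quasi}, such that
\begin{equation}\label{ind}
(\Box+q^{(j)})v^{(j)}=f+g^{(j)}+O(\rho),\qquad v^{(j)}\in\mathcal C_0^\infty(\Pi_{d'}),\qquad\supp g^{(j)}\subset F_j.
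\end{equation}
Moreover $q^{(j)}-q^{(0)}$ is supported in $\bigcup_{i<j}F_i$ and is $O(\rho)$ in $\mathcal C^N$.
\end{lem}

\begin{proof}
For $j=0$ we take $v^{(0)}=0$ and $g^{(0)}=-f$. Assume the claim for some $j\leq n$. We write $g=g^{(j)}$, $\psi=\psi_j$, $\mathcal P=\Box+q^{(j)}$ and $s'=(s_i)_{i\neq j}$.

Let $\kappa(s_j)$ be a real moderate cutoff that equals $1$ for $|s_j|\leq d$ and is supported in $|s_j|\leq d+\delta$. Let $a_0(s')$ be a real moderate cutoff that equals $1$ on the $s'$-projection of $F_j$ and is supported in the $s'$-projection of $F_{j+1}$. Then $\kappa=a_0=1$ on $\supp g$. Define moderate families by $a_{k+1}=\frac i2I_j\mathcal Pa_k$, so that
\[\pd_{s_j}a_0=0,\qquad2i\pd_{s_j}a_{k+1}+\mathcal Pa_k=0.\]
For $\Lambda\geq1$ we put
\[w=e^{i\Lambda\psi}\sum_{k=0}^{N+2}\Lambda^{N+1-k}a_k+\frac{e^{2i\Lambda\psi}}{4i\Lambda}I_jg.\]
This function vanishes unless $s'\in\supp a_0$. By \eqref{tr} the sum telescopes, and
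\begin{equation}\label{Pw}
\mathcal Pw=ge^{2i\Lambda\psi}+\Lambda^{-1}\Big(e^{i\Lambda\psi}\mathcal Pa_{N+2}+\frac{e^{2i\Lambda\psi}}{4i}\mathcal PI_jg\Big).
\end{equation}
We define
\[q^{(j+1)}=q^{(j)}-2\Lambda^{-N-1}g\cos(\Lambda\psi),\qquad v^{(j+1)}=v^{(j)}+\kappa\re w,\qquad g^{(j+1)}=[\Box,\kappa]\re w.\]
On the support of $g^{(j+1)}$ we have $d\leq|s_j|\leq d+\delta$ and $s'\in\supp a_0$, so this support lies in $F_{j+1}$. The other two support conditions are clear for small $\rho$.

In the next three estimates, the exponent $M$ and the implied constants are independent of $\rho$ and $\Lambda$. By \eqref{ind} and \eqref{Pw},
\[\mathcal Pv^{(j+1)}=f+g+g\cos(2\Lambda\psi)+g^{(j+1)}+O(\rho)+O(\rho^{-M}\Lambda^{-1}).\]
Since $\kappa a_0=1$ on $\supp g$,
\[(q^{(j+1)}-q^{(j)})v^{(j+1)}=-2g\cos^2(\Lambda\psi)+O(\rho^{-M}\Lambda^{-1}).\]
Also $\norm{q^{(j+1)}-q^{(j)}}_{\mathcal C^N}=O(\rho^{-M}\Lambda^{-1})$. We add the first two relations, use $1+\cos(2\Lambda\psi)=2\cos^2(\Lambda\psi)$, and choose $\Lambda=\rho^{-M-1}$. This gives \eqref{ind} for $j+1$. The new families are moderate because $\Lambda$ is a fixed power of $\rho$.
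\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Write $\hat q=q^{(n+1)}$, $\hat v=v^{(n+1)}$ and $g=g^{(n+1)}$. On $F_0\cup\dots\cup F_n$ we have $|s_n|\leq c_n<d$, so for small $\rho$ this set does not meet $\supp\Phi$. Hence
\[(\Box+\hat q)\Phi=(\Box+q^{(0)})\Phi=O(\rho^k)\quad\text{for every }k.\]
Moreover $\Phi\geq\frac12$ on $F_{n+1}$, which contains $\supp g$. So $g/\Phi$, extended by zero, is smooth. For $K>0$ put
\[\tilde q=\hat q-\frac g{K\Phi},\qquad v=\hat v+K\Phi.\]
By \eqref{ind},
\[(\Box+\tilde q)v=f+O(\rho)+K(\Box+\hat q)\Phi-\frac{g\hat v}{K\Phi}.\]
Since $g$ and $\hat v$ are moderate, we can fix $M$ such that, with $K=\rho^{-M}$, both $g/(K\Phi)$ and $g\hat v/(K\Phi)$ are $O(\rho)$. Then $(\Box+\tilde q)v=f+O(\rho)$. Finally,
\[\tilde q-q=(q^{(0)}-q)+(\hat q-q^{(0)})-\frac g{K\Phi}.\]
All three terms tend to zero in $L^rL^p$, and they are supported in $\Pi_{d'}$ for small $\rho$. The second term tends to zero in $\mathcal C^N$, and the other two are supported in $U$ for small $\rho$. It remains to take $\rho$ small enough.
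\end{proof}

\subsection{Completion of the proof of Theorem \ref{t2}}
Fix a countable set $\mathcal F$ that is dense, for the uniform norm, among the real valued functions of $\mathcal C_0^\infty(\Pi)$. Let $(f_k)_{k\geq1}$ be a sequence in $\mathcal F$ in which each element of $\mathcal F$ occurs infinitely often. Choose numbers $0=d_0'<d_1<d_1'<d_2<d_2'<\cdots$ tending to $D$, with $\supp f_k\subset\Pi_{d_k}$. Let $U_k$ be a neighborhood of $\mathcal V_{d_k}$ that lies within distance $1/k$ of $\mathcal V_{d_k}$ and does not meet $\Pi_{d_{k-1}'}$.

Starting from $q_0$, we obtain $(q_k,v_k)$ by applying Proposition \ref{step} to $q_{k-1}$ and $f_k$, with the parameters $d_k$, $d_k'$, $U_k$, $N=k$ and
\[\epsilon_k=2^{-k}\epsilon\Big(1+\sum_{1\leq i<k}\norm{v_i}_{L^\infty}\Big)^{-1}.\]
The sequence $(q_k)$ converges in $L^rL^p$ to a real function $q$ that satisfies (i). A compact set that is disjoint from $\mathcal V_D$ meets only finitely many of the sets $U_k$. So the convergence also holds in $\mathcal C^\infty(\R^{1+n}\setminus\mathcal V_D)$, which gives (ii).

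For $l>k$, the support of $v_k$ does not meet $U_l$. Therefore
\[\norm{(\Box+q)v_k-f_k}_{L^\infty}\leq\epsilon_k+\sum_{l>k}\epsilon_l\norm{v_k}_{L^\infty}\leq2^{1-k}\epsilon.\]
Let $u\in L^1(\Pi)$ solve $\Box u+qu=0$ in $\Pi$. Since $v_k\in\mathcal C_0^\infty(\Pi)$, we have $\int_\Pi u\,(\Box+q)v_k=0$. Hence
\[\Big|\int_\Pi uf_k\Big|\leq2^{1-k}\epsilon\,\norm u_{L^1(\Pi)},\qquad k\geq1.\]
It follows that $\int_\Pi uf=0$ for all $f\in\mathcal F$, and so $u=0$. This is (iii).

For the last assertion we take $q_0=0$. The resulting potential $q$ is not zero, because of (iii). We repeat the construction with $\epsilon<\norm q_{L^rL^p}$ and obtain a second potential $q'\neq q$. Let $u\in L^1(Q)$ solve \eqref{wave} for one of these two potentials. Then $u=0$ on $\Pi$, so $qu=q'u=0$ almost everywhere in $Q$. Hence $u$ solves \eqref{wave} for the other potential as well.\qed

\section{Proof of Theorem \ref{t3}}

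In both cases we verify the hypotheses of Proposition \ref{key}. Both cases lie in the range \eqref{A}. With $(a,b)$ as in Subsection 3.1 we have $b\leq\frac{2(n+1)}{n-1}$, so the Sobolev embedding and \eqref{hold} give continuous inclusions $\mathcal K(Q)\subset L^aL^b\subset X_{q_j}$.

\subsection{The case $p>n$}
Multiplication by $q_j(t,\cdot)$ maps $H^1(\Omega)$ to $L^2(\Omega)$, with a norm that is integrable in $t$. By Duhamel's formula and Gronwall's lemma, for $F\in L^1L^2$ the problem
\[(\Box+q_j)w=F,\qquad w_{|\Sigma}=0,\qquad w_{|t=0}=\pd_tw_{|t=0}=0\]
has a unique solution in $\mathcal K(Q)$, and $\norm w_{\mathcal K(Q)}\leq C\norm F_{L^1L^2}$. Let $w_{j,\xi}$ be the solution for $F=-q_je_\xi$, and put $u_{j,\xi}=e_\xi+w_{j,\xi}$. These functions solve \eqref{wave} for $q_j$ and vanish at $t=0$. They are bounded and continuous in $\xi$ with values in $X_{q_j}$. The functions $w_{2,\xi}$ are bounded in $H^1(Q)$, so they form a relatively compact subset of $L^2(Q)$.

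By hypothesis, there is a solution $u\in\mathcal K(Q)$ for $q_1$ with $u_{|t=0}=0$ and $\tau u=\tau u_{2,\xi}$. It has the same initial and Dirichlet data as $u_{1,\xi}$, so $u=u_{1,\xi}$. Thus $\tau u_{1,\xi}=\tau u_{2,\xi}$, and Proposition \ref{key} gives $q_1=q_2$.

\begin{rem}\label{rHK}
The class of $u$ was used only to conclude that $u=u_{1,\xi}$. Under the hypotheses of Theorems 1.2 and 1.3 of \cite{HK}, where $u\in H^1(Q)$ or $u\in L^2(0,T;H^1(\Omega))$, the same conclusion follows from the uniqueness statements in \cite[Propositions 2.2 and 2.3]{HK}. So the argument above also proves these two theorems.
\end{rem}

\subsection{The case $V=\Sigma$}
As in Subsection 3.1 we may assume \eqref{crit}, and we still have $p>\frac{2n}3\geq2$. Then $r<2$. Let $u_{j,\xi}$ be the solutions given by Lemma \ref{go} for $q=q_j$. We only have to prove that $\tau u_{1,\xi}=\tau u_{2,\xi}$.

Put $a_1=r'$ and $\frac1{b_1}=\frac12-\frac1p$. Then $a_1>2$, $b_1<\infty$ and $\frac1{a_1}+\frac n{b_1}=\frac n2-1$. Since $p\geq\frac{n+1}2$, the pair $(a_1,b_1)$ is a Strichartz pair. So \eqref{str} holds for it, with $(\tilde a,\tilde b)=(\infty,2)$ and $\gamma=1$. Multiplication by $q_2$ maps $L^{a_1}L^{b_1}$ to $L^1L^2$. The splitting argument of Lemma \ref{go} therefore gives a solution of $u+E(q_2u)=e_\xi$ in $L^{a_1}L^{b_1}$. By \eqref{str} this solution belongs to $\mathcal K(Q)\subset L^aL^b$, so it equals $u_{2,\xi}$. Hence $u_{2,\xi}\in\mathcal K(Q)$.

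By hypothesis, there is a solution $u\in\mathcal K(Q)$ for $q_1$ with $u_{|t=0}=0$ and $\tau u=\tau u_{2,\xi}$. Both lateral traces of $w=u-u_{2,\xi}$ vanish. So the extension of $w$ by zero solves $\Box w=q_2u_{2,\xi}-q_1u$ in $(0,T)\times\R^n$, with zero Cauchy data at $t=0$. Therefore $w=E(q_2u_{2,\xi}-q_1u)$, which means that
\[u+E(q_1u)=u_{2,\xi}+E(q_2u_{2,\xi})=e_\xi.\]
Since $u\in L^aL^b$, Lemma \ref{go} gives $u=u_{1,\xi}$. Proposition \ref{key} now shows that $q_1=q_2$.\qed

\end{document}
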